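\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}
\title[Higher order Caffarelli-Kohn-Nirenberg inequalities]{Two integral identities and their applications to higher order Caffarelli-Kohn-Nirenberg inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply two integral identities to weighted Sobolev inequalities. We show that, at every order, the extremals of the Caffarelli-Kohn-Nirenberg inequality are radial exactly up to the Felli-Schneider curve, and we find the sharp constant. The second order case confirms a conjecture of Deng and Tian. We also prove radial symmetry for Lin's weighted Rellich-Sobolev inequality in a range where one of the weights is increasing.
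\end{abstract}
\maketitle

\section{Introduction}

Given $n\geq2$ and real numbers $\alpha,\beta$ with $\beta>\alpha-2$, consider the operator
$$\cL u:=|y|^{-\beta}\dv(|y|^{\alpha}\nabla u),\qquad y\in\R^n\setminus\{0\},$$
realized in $L^2(|y|^\beta\ud y)$ as the Friedrichs extension from $C_c^\infty(\R^n\setminus\{0\})$. Its scaling is described by
\begin{equation}\label{aN}
a:=\frac{2+\beta-\alpha}{2},\qquad N:=\frac{n+\beta}{a}.
\end{equation}
Suppose that $N\geq n$ and $0<s<N/2$, and put $b:=\frac N2-s$ and $q:=\frac Nb$. The Caffarelli-Kohn-Nirenberg inequality of order $s$ reads
\begin{equation}\label{CKN}
\int_{\R^n}|(-\cL)^{s/2}u|^2|y|^\beta\ud y\geq\mathcal S\Big(\int_{\R^n}|u|^q|y|^\beta\ud y\Big)^{2/q}.
\end{equation}
Here $\mathcal S$ is the best constant, and $u$ ranges over the completion of $C_c^\infty(\R^n\setminus\{0\})$ with respect to the left side. For $s=1$ this is the inequality of \cite{CKN}. For $s=2$ it becomes
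\begin{equation}\label{CKN2}
\int_{\R^n}|y|^{-\beta}|\dv(|y|^\alpha\nabla u)|^2\ud y\geq\mathcal S\Big(\int_{\R^n}|u|^q|y|^\beta\ud y\Big)^{2/q}
\end{equation}
with $q=\frac{2(n+\beta)}{n-4+2\alpha-\beta}$.

Although \eqref{CKN} is rotation invariant, its extremals need not be radial. For $s=1$ this was discovered by Catrina and Wang \cite{CW}. Felli and Schneider \cite{FS} showed that the radial solution is unstable when $\beta$ exceeds
\begin{equation}\label{FS}
\beta_{FS}(\alpha):=-n+\sqrt{(n-2+\alpha)^2+4(n-1)}.
\end{equation}
The converse was later proved by an argument of Obata type.

\begin{theorem}\label{thm:DEL}(Dolbeault-Esteban-Loss theorem in \cite{DEL})
Let $s=1$, $N>n$ and $\beta\leq\beta_{FS}(\alpha)$. Then the extremals of \eqref{CKN} are radial.
\end{theorem}

Deng and Tian found the same curve in the second order problem.

\begin{theorem}\label{thm:DT}(Deng-Tian theorem in \cite{DT1})
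Let $n\geq5$, $\alpha>0$ and $\beta_{FS}(\alpha)<\beta<\frac{n\alpha}{n-2}$. Then no extremal of \eqref{CKN2} is radial.
\end{theorem}

They also proved symmetry on the edge $\beta=\frac{n\alpha}{n-2}$, $2-n<\alpha<0$, and conjectured that it holds whenever $\beta\leq\beta_{FS}(\alpha)$.

Our approach resembles the work of Li and Wei \cite{LW} on Q-curvature. Building on Gursky \cite{Gur}, V\'etois \cite{Vet} and Case \cite{Case}, they evaluate $\int\langle\nabla Q_g,\nabla u\rangle\ud v_g$ for a conformally Einstein metric $g=u^2g_0$ whose Q-curvature is allowed to vary. A maximum principle of Gursky and Malchiodi \cite{GM} makes the resulting expression nonnegative. For a subcritical equation, the monotonicity of $Q_g$ gives the opposite sign, and rigidity follows.

We borrow the last of these three steps. On the curve $\beta=\beta_{FS}(\alpha)$, $\alpha>0$, however, the Bochner term of $\cL$ has no pointwise sign. We therefore pair the gradient of the curvature with that of an $\cL$-harmonic function, in the manner of Kazdan and Warner \cite{KW}. Put $f=(-\cL)^su$, $Q=u^{1-q}f$ and $\ell=|y|^{a-1}y_1$. In the notation of Section \ref{sect:2}, our identity says that on this curve $\int\langle\nabla Q,\nabla\ell\rangle u^q\ud\mu$ is a positive multiple of
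\begin{equation}\label{intro identity}
\int_0^\infty\tau^{s-1}\int_0^\tau\int\frac{\theta_1}{r^3}\,\nabla_\theta P_\sigma f\cdot\nabla_\theta P_{\tau-\sigma}f\ud\mu\ud\sigma\ud\tau ,
\end{equation}
where $P_\tau$ is the heat semigroup. A maximum principle in a quarter space gives \eqref{intro identity} a sign. This leads to our main result.

\begin{theorem}\label{thm:main}
Let $n\geq2$, $\beta>\alpha-2$, $N\geq n$ and $0<s<N/2$. Set
$$\mathcal S_*:=a^{2s}\,\frac{\Gamma(\frac N2+s)}{\Gamma(\frac N2-s)}\Big(\frac{\omega}{a}\Big)^{2s/N},\qquad \omega:=|\Sp|\frac{\sqrt\pi\,\Gamma(\frac N2)}{\Gamma(\frac{N+1}2)}.$$
\begin{enumerate}
\item If $\beta\leq\beta_{FS}(\alpha)$, then $\mathcal S=\mathcal S_*$. The extremals of \eqref{CKN} are exactly the functions
$$C\big(\lambda+|y|^{2a}\big)^{-b},\qquad C\neq0,\ \lambda>0,$$
together with their translates when $\alpha=\beta=0$.
\item If $\beta>\beta_{FS}(\alpha)$, then $\mathcal S<\mathcal S_*$ and no extremal is radial.
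\end{enumerate}
\end{theorem}

\begin{remark}
The case $s=2$ proves the conjecture of Deng and Tian. The case $s=1$ gives another proof of Theorem \ref{thm:DEL}. The case $\alpha=\beta=0$ is Lieb's theorem \cite{Lieb}, which we use when $N=n$.
\end{remark}

Theorem \ref{thm:main} rests on a Liouville type theorem for solutions that need not be minimizers. We call a function \emph{monotone} if it depends only on $|y|$ and $y_1/|y|$ and is nondecreasing in the second variable.

\begin{theorem}\label{thm:Liouville}
Let $\beta=\beta_{FS}(\alpha)$, $N>n$, $0<s<N/2$ and $2<m\leq q$. Then every positive monotone solution of
\begin{equation}\label{subcritical}
(-\cL)^su=\big(1+|y|^{2a}\big)^{-(q-m)b}u^{m-1}
\end{equation}
in the energy space of \eqref{CKN} is radial.
\end{theorem}

The same scheme applies to the second order inequality of Lin \cite{Lin},
\begin{equation}\label{Lin}
\int_{\R^n}|y|^\gamma|\Delta u|^2\ud y\geq\mathcal R\Big(\int_{\R^n}|y|^{\eta}|u|^p\ud y\Big)^{2/p},\qquad\eta=\frac{p(n-4+\gamma)}2-n,
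\end{equation}
where $n\geq5$, $4-n<\gamma<n$ and $2<p\leq\frac{2n}{n-4}$. Caldiroli and Musina \cite{CM} showed that the best constant $\mathcal R_{rad}$ for radial functions is attained, and they gave conditions for symmetry breaking.

\begin{theorem}\label{thm:Lin}
Let $n\geq5$.
\begin{enumerate}
\item If $4-n<\gamma<0$ or $4<\gamma<n$, then for all $2<p\leq\frac{2n}{n-4}$ one has $\mathcal R=\mathcal R_{rad}$, and every extremal of \eqref{Lin} is radial.
\item If $0<\gamma<4$ and $p=\frac{2n}{n-4}$, then $\mathcal R$ equals its value at $\gamma=0$ and is not attained.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (2) shows that the endpoints $0$ and $4$ in part (1) are optimal. The Euler-Lagrange system of \eqref{Lin} is $-\Delta u=|y|^{-\gamma}w$, $-\Delta w=|y|^\eta u^{p-1}$. Schwarz symmetrization and moving planes apply directly when both weights are nonincreasing. In part (1) one of the weights is always increasing.
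\end{remark}

We should mention a second route to the constant in Theorem \ref{thm:main}(1). Comparison by symmetrization is available wherever centered balls are isoperimetric for the volume density $|y|^\beta$ and the perimeter density $|y|^{(\alpha+\beta)/2}$. Alvino, Brock, Chiacchio, Mercaldo and Posteraro \cite{ABCMP} proved this isoperimetric property in part of the range. It is the $L^1$ endpoint of the first order $L^p$ problem, which was treated very recently by Fan, Li and Zhang \cite{FLZ}. Our proofs do not use these results.

We do not classify all positive solutions, as \cite{DEL} does for $s=1$. Nor do we locate the threshold in $p$ for \eqref{Lin} when $0<\gamma<4$.

The paper has two further sections. In Section \ref{sect:2} we move both problems to a cylinder, prove the two identities and deduce a rigidity inequality. Section \ref{sect:3} contains the maximum principle and the proofs of Theorems \ref{thm:Liouville}, \ref{thm:main} and \ref{thm:Lin}.

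\section{Integral identities on the cylinder}\label{sect:2}

We first fix notation. Let $\Sigma=\R\times\Sp$, with coordinates $(t,\theta)$ and $L^2$ product $\langle\cdot,\cdot\rangle$, and write $x=\theta_1$. For $\kappa>0$ put
$$B=\sqrt{-\kappa\Delta_\theta+\big(\tfrac{N-2}{2}\big)^2},\qquad \kappa_*=\frac{N-1}{n-1}.$$
Let $B_j$ be the value of $B$ on spherical harmonics of degree $j$. Then $B_0=\frac N2-1$, and $B_1=\frac N2$ when $\kappa=\kappa_*$. We write $\hat k(w)=\int_0^\infty e^{-w\tau}k(\tau)\ud\tau$, and $\xi$ is the Fourier variable dual to $t$.

\medskip\noindent
\emph{Case I: inequality \eqref{CKN}.} Put $r=|y|^a=e^t$ and $\kappa=a^{-2}$. Then $\cL=a^2L$ and $|y|^\beta\ud y=a^{-1}\ud\mu$, where
$$L=\partial_r^2+\frac{N-1}r\partial_r+\frac\kappa{r^2}\Delta_\theta,\qquad \ud\mu=r^{N-1}\ud r\ud\theta .$$
Thus $L$ is the $\mu$-weighted Laplacian of the cone metric $\mathrm dr^2+\kappa^{-1}r^2\mathrm d\theta^2$. Since $4a^2(N-1)=(n+\beta)^2-(n-2+\alpha)^2$, the condition $\beta\leq\beta_{FS}(\alpha)$ means $\kappa\geq\kappa_*$.

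On harmonics of degree $j$, the Hankel transform of order $B_j$ diagonalizes $L$. The Mellin transform of $J_\nu$ is $2^{z-1}\Gamma(\frac{\nu+z}2)/\Gamma(\frac{\nu-z}2+1)$. Using it at $z=1+s+i\xi$, we obtain for $u=r^{-b}U$
\begin{equation}\label{P}
\int|(-L)^{s/2}u|^2\ud\mu=\langle U,\cP U\rangle,\qquad \cP=|\hat k(B+i\xi)|^{-2},
\end{equation}
where
$$k(\tau)=\frac{\sinh^{s-1}\tau}{\Gamma(s)},\qquad \hat k(w)=2^{-s}\frac{\Gamma(\frac{w+1-s}2)}{\Gamma(\frac{w+1+s}2)}.$$
Hence $\mathcal S=a^{2s-2s/N}\inf\langle U,\cP U\rangle/\|U\|_q^2$.

\medskip\noindent
\emph{Case II: inequality \eqref{Lin}.} Here we set $N=n$, $\kappa=\kappa_*=1$ and $s=2$, so that $b=\frac{n-4}2$ and $q=\frac{2n}{n-4}$. Put $r=|y|=e^t$ and $A=|\gamma-2|/2$, so that $A<B_0$. For the function $r^{-(n-4+\gamma)/2}U$, the left side of \eqref{Lin} is $\|((\partial_t-\frac{\gamma-2}2)^2-B^2)U\|_2^2$. This equals $\langle U,\cP U\rangle$, with $\cP$ as in \eqref{P} and
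$$k(\tau)=\frac{\sinh A\tau}{A},\qquad\hat k(w)=\frac1{w^2-A^2}.$$
(For $A=0$ read $k(\tau)=\tau$.) Hence $\mathcal R=\inf\langle U,\cP U\rangle/\|U\|_p^2$.

\medskip
In both cases $\cP$ is comparable to $(1+\xi^2+B^2)^s$. So the energy space is $H^s(\Sigma)$, which embeds in $L^m(\Sigma)$ for $2\leq m\leq q$. The inverse $\cG=\cP^{-1}$ is
\begin{equation}\label{G1}
\cG F(t)=\int_0^\infty\!\!\int_0^\infty k(\sigma)k(\tau)\,e^{-(\sigma+\tau)B}F(t+\sigma-\tau)\ud\sigma\ud\tau .
\end{equation}
The subordination formula $e^{-TB}=\int_0^\infty\frac{T}{2\sqrt{\pi h^3}}e^{-T^2/4h}e^{-hB^2}\ud h$ turns this into
\begin{equation}\label{G2}
\cG F(t)=\int_\R\int_0^\infty\varrho(t-t',h)\,e^{\kappa h\Delta_\theta}F(t')\ud h\ud t',
\end{equation}
where $\varrho$ is positive, even in its first variable and independent of $\kappa$.

Given $F$ on $\Sigma$, we always write
$$U=\cG F,\qquad u=r^{-b}U,\qquad f=r^{b-N}F.$$
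In Case I let $P_\tau=e^{\tau L}$. For $F\geq0$ one has
\begin{equation}\label{heat}
u=\frac1{\Gamma(s)}\int_0^\infty\tau^{s-1}P_\tau f\ud\tau .
\end{equation}
Indeed, the computation leading to \eqref{P}, with $-s$ in place of $s$, gives \eqref{heat} for test functions, and both sides are integral operators with positive kernels.

For the rest of this section let $\kappa=\kappa_*$. Then $\ell=rx$ satisfies $L\ell=0$. Its gradient
$$X=x\,\partial_r+\frac\kappa r\nabla_\theta x\cdot\nabla_\theta$$
is a bounded vector field on the cone with zero $\mu$-divergence. Define
\begin{equation}\label{I}
\cI(F):=-\int f\,Xu\ud\mu=-\int_\R e^{-t}\int_{\Sp}F\big[x(U_t-bU)+\kappa\nabla_\theta x\cdot\nabla_\theta U\big]\ud\theta\ud t ,
\end{equation}
where the angular integral is taken first.

\begin{theorem}\label{thm:id1}(First identity)
In Case I let $\kappa=\kappa_*$ and $N>n$. Let $F>0$ be a $C^1$ function with $F+|\nabla F|\leq Ce^{-\delta|t|}$ for some $\delta>s+1$, and put $Q=u^{1-q}f$. Then
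\begin{align*}
\frac1q\int\langle\nabla Q,\nabla\ell\rangle u^q\ud\mu&=\cI(F)\\
&=\frac{\kappa(\kappa-1)}{\Gamma(s)}\int_0^\infty\tau^{s-1}\int_0^\tau\int\frac x{r^3}\nabla_\theta P_\sigma f\cdot\nabla_\theta P_{\tau-\sigma}f\ud\mu\ud\sigma\ud\tau .
\end{align*}
\end{theorem}

\begin{proof}
Since $\cG$ commutes with translations and rotations, $U$ is bounded in $C^1(\Sigma)$. The decay of $F$ then gives $\int X(fu)\ud\mu=0$, so $\cI(F)=\int u\,Xf\ud\mu$. The first equality follows from $u^qXQ=uXf-(q-1)fXu$.

Next we claim that, for every $g$ in the form domain of $L$,
\begin{equation}\label{comm}
\int Xg\,P_\tau g\ud\mu=\kappa(\kappa-1)\int_0^\tau\int\frac x{r^3}\nabla_\theta P_\sigma g\cdot\nabla_\theta P_{\tau-\sigma}g\ud\mu\ud\sigma .
\end{equation}
The Hessian of $\ell$ in the cone metric is $-(1-\kappa^{-1})\,rx\,\mathrm d\theta^2$. For smooth $v,w$ it follows that
\begin{align}
&\dv_\mu\big(Xv\,\nabla w+Xw\,\nabla v-\langle\nabla v,\nabla w\rangle X\big)\label{div}\\
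&\qquad=Xv\,Lw+Xw\,Lv-2\kappa(\kappa-1)\frac x{r^3}\nabla_\theta v\cdot\nabla_\theta w.\nonumber
\end{align}

Suppose first that $g$ is smooth, compactly supported away from the vertex, and a finite sum of spherical harmonics. Take $v=P_\sigma g$ and $w=P_{\tau-\sigma}g$. The heat kernel in degree $j$ is
$$\frac{(rr')^{-B_0}}{2\sigma}\,e^{-(r^2+r'^2)/4\sigma}I_{B_j}\Big(\frac{rr'}{2\sigma}\Big),$$
and $B_j-B_0\geq1$ for $j\geq1$. Therefore $v,w,Lv,Lw$ and their gradients are bounded and decay rapidly at infinity, and no boundary terms arise. By \eqref{div},
$$\frac{\mathrm d}{\mathrm d\sigma}\int w\,Xv\ud\mu=-\int(Lw\,Xv+Xw\,Lv)\ud\mu=-2\kappa(\kappa-1)\int\frac x{r^3}\nabla_\theta v\cdot\nabla_\theta w\ud\mu .$$
The integral $\int w\,Xv\ud\mu$ equals $\int Xg\,P_\tau g\ud\mu$ at $\sigma=0$, and its negative at $\sigma=\tau$. This proves \eqref{comm} for such $g$.

These functions are dense in the form domain, and the left side of \eqref{comm} is continuous there. For the right side, write $v=r^{2-N/2}\tilde v$. Then $\|Lv\|_{L^2(\mu)}$ is the $L^2(\Sigma)$ norm of the multiplier $|(B+i\xi)^2-1|$ applied to $\tilde v$. In degree $j\geq1$ this multiplier is at least $B_j^2-1$, and $B_j\geq N/2>1$. Thus $\|r^{-2}\nabla_\theta v\|\leq C\|Lv\|$, with norms in $L^2(\mu)$. Consequently
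$$\|r^{-3/2}\nabla_\theta P_\sigma g\|^2\leq C\|(-L)^{1/2}P_\sigma g\|\,\|LP_\sigma g\|\leq C\sigma^{-3/2}\|g\|^2 .$$
Since $\sigma^{-3/4}(\tau-\sigma)^{-3/4}$ is integrable, the right side of \eqref{comm} is continuous in $L^2(\mu)$. The claim follows.

Because $\delta>s+1$, the functions $f$, $f/r$ and $|\nabla f|$ lie in $L^2(\mu)$. So we may take $g=f$. Multiply \eqref{comm} by $\tau^{s-1}/\Gamma(s)$, integrate in $\tau$ and use \eqref{heat}. Fubini's theorem applies on the left, since $\int|Xf|\,u\ud\mu<\infty$.
\end{proof}

For the second identity, recall that multiplication by $x$ splits as $x_++x_-$. Here $x_\pm$ changes the degree of a spherical harmonic by $\pm1$, and $x_-$ is the adjoint of $x_+$. Let $\mathcal N$ be the Dirichlet-to-Neumann map of the unit ball. It acts as $j$ in degree $j$, so $2x_-=x\mathcal N+x-\mathcal Nx$ as operators. The Poisson formula gives
$$\mathcal NF(\theta)=\frac2{|\Sp|}\,\mathrm{p.v.}\!\int_{\Sp}\frac{F(\theta)-F(\theta')}{|\theta-\theta'|^n}\ud\theta' .$$
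Since $\mathcal N$ fixes the function $x$, we obtain for $F\in C^1(\Sp)$
\begin{equation}\label{lower}
x_-F(\theta)=\frac1{|\Sp|}\int_{\Sp}\frac{(\theta_1-\theta_1')\big(F(\theta)-F(\theta')\big)}{|\theta-\theta'|^n}\ud\theta' .
\end{equation}
We denote by $F^\perp$ the function $F$ minus its spherical mean.

\begin{theorem}\label{thm:id2}(Second identity)
In Case II suppose that $F$ and $e^{-t}F^\perp$ belong to $L^2(\Sigma)$. Then
$$\cI(F)=4(A^2-1)\int_\Sigma e^{-t}\,(x_-F)\,\widetilde U,\qquad \widetilde U(t):=\int_0^\infty k(\tau)e^{-\tau(B+2)}U(t+\tau)\ud\tau .$$
\end{theorem}

\begin{proof}
Let $Y$ be a harmonic of degree $j$. Expanding $\Delta_\theta(xY)$ gives
$$\nabla_\theta x\cdot\nabla_\theta Y=-j\,x_+Y+(j+n-2)\,x_-Y.$$
Let $w=B-\partial_t$, with adjoint $\bar w=B+\partial_t$. Then $U=\hat k(w)\hat k(\bar w)F$. Since $B_j=j+b+1$,
$$x(\partial_t-b)+\nabla_\theta x\cdot\nabla_\theta=-x_+(w-1)+(\bar w+2)x_- .$$
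Put $Z=e^{-t}x_-F=e^{-t}x_-F^\perp\in L^2(\Sigma)$. The relations $x_-B=(B+1)x_-$ and $e^{-t}\partial_t=(\partial_t+1)e^{-t}$, applied in \eqref{G1}, give
$$e^{-t}(\bar w+2)x_-U=(\bar w+3)\hat k(\bar w+2)\hat k(w)Z .$$
Inserting these formulas in \eqref{I}, we find
$$\cI(F)=\big\langle Z,\big[(w-1)\hat k(w)-(w+3)\hat k(w+2)\big]\hat k(\bar w)F\big\rangle .$$
The bracket equals $4(A^2-1)\hat k(w)\hat k(w+2)$. Finally, $\hat k(w+2)U=\widetilde U$.
\end{proof}

To read off signs we use reflections. Put $R=\theta_2\partial_{\theta_1}-\theta_1\partial_{\theta_2}$, so that $RF=\theta_2F_x$ when $F=F(t,x)$. Let $F^*$ be the composition of $F$ with $\theta_1\mapsto-\theta_1$, and set
$$\Omega_1=\{\theta\in\Sp:\theta_2>0\},\qquad\Omega_2=\{\theta\in\Sp:\theta_1>0,\ \theta_2>0\}.$$
The same letters denote the parts of the cylinder and of the cone lying over these sets.

On functions odd in $\theta_2$, the semigroup $e^{h\Delta_\theta}$ acts as the Dirichlet heat semigroup of $\Omega_1$. On functions odd in both $\theta_1$ and $\theta_2$, it acts as that of $\Omega_2$. The same is true of $P_\tau$ on the cone. All these Dirichlet kernels are positive, and on $\Omega_2\times\Omega_2$ the kernel of $\Omega_2$ is strictly smaller than that of $\Omega_1$. Let $\cG_{\Omega_i}$ be the symmetric operator obtained from \eqref{G2} with the Dirichlet semigroup of $\Omega_i$.

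We say that a monotone $C^1$ function $F$ is \emph{tilted} if $RF\geq(RF)^*$ in $\Omega_2$, with strict inequality somewhere.

\begin{corollary}\label{cor:rigidity}
The inequality $\cI(F)>0$ holds in each of the following situations.
\begin{enumerate}
\item $F$ is as in Theorem \ref{thm:id1} and is tilted.
\item $A>1$, and $F$ is as in Theorem \ref{thm:id2}, positive, $C^1$, monotone and not radial.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Put $\psi_\sigma=RP_\sigma f=P_\sigma Rf$. The function $Rf$ is odd in $\theta_2$ and nonnegative in $\Omega_1$. The function $Rf-(Rf)^*$ is odd in $\theta_1$ and $\theta_2$ and nonnegative in $\Omega_2$. Neither vanishes identically, so $\psi_\sigma>\psi_\sigma^*>0$ in $\Omega_2$.

For fixed $x$, the mean of $\theta_2^2$ is $(1-x^2)/(n-1)$. Therefore
$$\int\frac x{r^3}\nabla_\theta P_\sigma f\cdot\nabla_\theta P_{\sigma'}f\ud\mu=2(n-1)\int_{\Omega_2}\frac x{r^3}\big(\psi_\sigma\psi_{\sigma'}-\psi_\sigma^*\psi_{\sigma'}^*\big)\ud\mu>0 .$$
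Since $\kappa_*>1$, Theorem \ref{thm:id1} gives the claim.

(2) Here $\widetilde U>0$, and $x_-F>0$ on every sphere where $F$ is not constant, by \eqref{lower}. Now apply Theorem \ref{thm:id2}.
\end{proof}

\section{Applications}\label{sect:3}

Up to the end of Lemma \ref{lem:min} we work in one of two settings:
\begin{itemize}
\item Case I, with $\kappa=\kappa_*$, $N>n$ and $p=q$;
\item Case II, with $1<A<B_0$ and $2<p\leq q$.
\end{itemize}
Fix $2<m\leq p$ and put $K=(\cosh t)^{-(p-m)b}$. We study the nonnegative solutions $U\in H^s(\Sigma)\setminus\{0\}$ of
\begin{equation}\label{EL}
U=\cG F,\qquad F=KU^{m-1},
\end{equation}
and we write $V=(m-1)KU^{m-2}$. In Case I, equation \eqref{EL} is \eqref{subcritical} up to a constant factor in $u$.

\begin{lemma}\label{lem:reg}
Such a solution is positive and $C^1$. Moreover $U$ and $|\nabla U|$ belong to $L^2(\Sigma)$ and tend to zero at infinity. The function $F$ satisfies the hypotheses of Theorem \ref{thm:id1} in Case I, and those of Theorem \ref{thm:id2} in Case II.
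\end{lemma}

\begin{proof}
By subordination,
$$\|e^{-TB}\|_{L^1\to L^\rho}\leq Ce^{-B_0T}\big(1+T^{-(n-1)(1-1/\rho)}\big).$$
Apply Minkowski's inequality to \eqref{G1} in the variable $T=\sigma+\tau$. For small $T$ the integrand is $O(T^{2s-1-n(1-1/\rho)})$, and for large $T$ it decays exponentially. So the kernel of $\cG$ is in $L^\rho$ whenever $0\leq1-\frac1\rho<\min(1,\frac{2s}n)$.

We have $1-\frac2m<\min(1,\frac{2s}n)$, except in Case II with $m=q$. Apart from this exception, finitely many applications of Young's inequality improve $U\in L^m$ to $U\in C_0(\Sigma)$.

In the exceptional case we first use the Brezis-Kato argument. Write $U^{m-2}=V_1+V_2$, with $\|V_1\|_{n/4}$ small and $V_2$ bounded, and take $\rho$ slightly larger than $m$. By the elliptic $W^{4,\rho}$ estimates for $\cP$ and the Sobolev embedding, $\cG V_1$ is a contraction on $L^m$ and on $L^\rho$. Also $\cG(V_2U)\in L^m\cap L^\rho$. Hence $U\in L^\rho$, and the iteration proceeds as before.

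Positivity follows from \eqref{G2}. Lipschitz functions vanishing at $0$ preserve $H^\sigma$ for $0\leq\sigma\leq1$, and $\cG$ gains $2s$ derivatives. So $U\in H^1$. If $D$ is $\partial_t$ or an infinitesimal rotation, then
\begin{equation}\label{DU}
DU=\cG\big(V\,DU+(DK)U^{m-1}\big),
\end{equation}
and Young's inequality again gives $DU\in C_0(\Sigma)$.

It remains to prove the decay. Let $\chi=\min(e^{\delta|t|},M)$, so that $\chi(t)\leq e^{\delta|t-t'|}\chi(t')$.

In Case I take $\delta<b$. By \eqref{G1}, $\|\chi U\|_\infty\leq C\|\chi VU\|_\infty$ with $C$ independent of $M$. Since $V\to0$ at infinity, this bounds $\|\chi U\|_\infty$ uniformly in $M$. The same argument applies to \eqref{DU}. Thus $U+|\nabla U|\leq Ce^{-\delta|t|}$. Then $F+|\nabla F|$ decays at the rate $(q-m)b+(m-1)\delta$. As $\delta\to b$, this rate tends to $\frac N2+s>s+1$.

In Case II take $\delta=1$. Since $B_1-1>A$, formula \eqref{G1} gives $\|\chi U^\perp\|_2\leq C\|\chi F^\perp\|_2$. On each sphere, $\|F^\perp(t)\|_2\leq\|V(t)\|_\infty\|U^\perp(t)\|_2$. Arguing as before, we get $e^{|t|}F^\perp\in L^2(\Sigma)$.
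\end{proof}

The next lemma plays the role that the Gursky-Malchiodi maximum principle plays in \cite{LW}. Regarding an angular derivative as a first eigenfunction in a half domain is a familiar device, see Pacella \cite{Pac}.

\begin{lemma}\label{lem:max}
If a solution $U$ of \eqref{EL} is monotone and not radial, then $F$ is tilted.
\end{lemma}

\begin{proof}
Put $\psi=RU$. By \eqref{DU}, $\psi=\cG_{\Omega_1}(V\psi)$ in $\Omega_1$, so $\psi>0$ there. Thus $U$ is strictly increasing in $x$. Since $m>2$, it follows that $V>V^*$ in $\Omega_2$. Comparing the two Dirichlet kernels, we also have
\begin{equation}\label{strict}
\cG_{\Omega_2}(V\psi)<\psi\quad\text{in }\Omega_2 .
\end{equation}
The function $\phi=\psi-\psi^*$ is odd in $\theta_1$ and in $\theta_2$. In $\Omega_2$ it satisfies
$$\phi=\cG_{\Omega_2}\big(V\phi+(V-V^*)\psi^*\big)\geq\cG_{\Omega_2}(V\phi).$$
So its negative part obeys $\phi^-\leq\cG_{\Omega_2}(V\phi^-)$. Multiplying by $V\psi$ and integrating, we get
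$$\int_{\Omega_2}V\phi^-\psi\leq\int_{\Omega_2}V\phi^-\,\cG_{\Omega_2}(V\psi).$$
In view of \eqref{strict}, this forces $\phi^-=0$. Therefore
$$RF-(RF)^*=V\phi+(V-V^*)\psi^*>0\quad\text{in }\Omega_2. \qedhere$$
\end{proof}

\vspace{1em}
\noindent
{\bf Proof of Theorem \ref{thm:Liouville}:}

We prove, in both settings, that every monotone solution of \eqref{EL} is radial. Suppose that $U$ is not. By Lemma \ref{lem:reg}, Lemma \ref{lem:max} and Corollary \ref{cor:rigidity}, we have $\cI(F)>0$.

On the other hand, put $M(t)=\int_{\Sp}xU^m\ud\theta$, which is nonnegative because $U$ is monotone. Using $-\kappa\Delta_\theta x=(N-1)x$ in \eqref{I} and integrating by parts, we obtain
\begin{align*}
m\,\cI(F)&=-\int_\R e^{-t}K\big[M'+(N-1-mb)M\big]\ud t\\
&=\int_\R e^{-t}\big[K'-(N-mb)K\big]M\ud t .
\end{align*}
There are no boundary terms, since $e^{-t}KM\in W^{1,1}(\R)$. In Case I this follows from the decay of $F$. In Case II it holds because $F$, $U$, $U_t$ and $e^{-t}F^\perp$, $e^{-t}U^\perp$, $e^{-t}U_t^\perp$ all lie in $L^2(\Sigma)$.

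Since $K'\leq(p-m)bK\leq(N-mb)K$, we get $\cI(F)\leq0$. This is a contradiction. \qed

\vspace{1em}
As in Hang and Yang \cite{HY}, we reach the sharp inequalities through compact problems. Put
\begin{equation}\label{Sm}
S_m=\inf_{U\in H^s(\Sigma)\setminus\{0\}}\frac{\langle U,\cP U\rangle}{\big(\int_\Sigma K|U|^m\big)^{2/m}}.
\end{equation}
By duality,
\begin{equation}\label{dual}
S_m^{-1}=\sup_{G\neq0}\frac{\langle KG,\cG(KG)\rangle}{\big(\int_\Sigma K|G|^{m'}\big)^{2/m'}},\qquad m'=\frac m{m-1},
\end{equation}
and the optimizers of the two problems correspond through $G=|U|^{m-2}U$.

Let $G^\sharp$ be the rearrangement of $|G|$, on each sphere, into a nondecreasing function of $x$. The heat kernel of $\Sp$ is a decreasing function of distance. So \eqref{G2} and the rearrangement inequality of Baernstein and Taylor \cite{BT} give
\begin{equation}\label{BT}
\langle G,\cG G\rangle\leq\langle|G|,\cG|G|\rangle\leq\langle G^\sharp,\cG G^\sharp\rangle .
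\end{equation}
This holds for every $\kappa>0$. The first inequality is strict if $G$ changes sign.

\begin{lemma}\label{lem:min}
Every minimizer of \eqref{Sm} is radial and of one sign. If $m<p$, a minimizer exists.
\end{lemma}

\begin{proof}
Let $U$ be a minimizer. By \eqref{dual} and \eqref{BT}, $U$ has one sign and $U^\sharp$ is also a minimizer. A multiple of $U^\sharp$ is a monotone solution of \eqref{EL}, so it is radial by the preceding proof. This means that $U$ is constant on each sphere.

If $m<p$, then $m$ is subcritical and $K\to0$ at infinity. So $H^s(\Sigma)$ embeds compactly in $L^m(K\ud t\ud\theta)$, and the infimum is attained.
\end{proof}

\vspace{1em}
\noindent
{\bf Proof of Theorem \ref{thm:main}:}

We are in Case I. Put $b'=\frac N2+s=(q-1)b$, $\Lambda=\Gamma(b')/\Gamma(b)$ and $S_*=\Lambda\,\omega^{2s/N}$. Note that $\omega=\int_\Sigma\cosh^{-N}t$. The Fourier transform of $\cosh^{-b}t$ is $2^{b-1}|\Gamma(\frac{b+i\xi}2)|^2/\Gamma(b)$, so
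\begin{equation}\label{bubble}
\cP(\cosh^{-b}t)=\Lambda\cosh^{-b'}t .
\end{equation}

For a number $\nu$, let $\cG_\nu$ be the convolution on $\R$ given by \eqref{G1} with $B$ replaced by $\nu$. Its kernel is positive and strictly decreasing in $\nu$. We have $(w+1+s)\hat k(w+2)=(w+1-s)\hat k(w)$. Taking $w=B_0\pm\partial_t$, we obtain for $F\in H^1(\R)$
\begin{equation}\label{inter}
\cG_{N/2}\big[e^{\pm t}(b'\pm\partial_t)F\big]=e^{\pm t}(b\pm\partial_t)\,\cG_{B_0}F .
\end{equation}

\medskip\noindent
\emph{Step 1: $\kappa=\kappa_*$.} If $N=n$, then $\alpha=\beta=0$, and the claim is Lieb's theorem \cite{Lieb}. So let $N>n$.

Let $U>0$ be a minimizer of \eqref{Sm}, normalized to solve \eqref{EL}. It is radial by Lemma \ref{lem:min}. Since $B_1=N/2$, the second variation in the directions $\zeta(t)x$ shows that
$$T:=V^{1/2}\cG_{N/2}V^{1/2}\leq1\quad\text{on }L^2(\R).$$
The operator $T$ is nonnegative and has a positive kernel. Hence, if $1$ is an eigenvalue of $T$, it is simple and has a positive eigenfunction \cite[Theorem XIII.43]{RS}.

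Put $\phi_\pm=e^{\pm t}(bU\pm U')$. By \eqref{inter} and \eqref{EL},
\begin{equation}\label{phi}
\phi_\pm=\cG_{N/2}\Big(V\phi_\pm+(q-m)b\,\frac F{\cosh t}\Big).
\end{equation}
The decay established in Lemma \ref{lem:reg} gives $V\phi_\pm^2=O(e^{(2-N+\epsilon)|t|})$ for every $\epsilon>0$. So $V^{1/2}\phi_\pm\in L^2(\R)$.

Suppose that $m<q$, and put $W=U\cosh^bt$. Then $\phi_+-\phi_-=2W'\cosh^{1-b}t$, and $V^{1/2}(\phi_+-\phi_-)$ is fixed by $T$. So $W$ is either constant or strictly monotone. Since $\partial_t\cG$ is skew,
$$0=m\int_\R FU'\ud t=-\int_\R K'U^m\ud t=(q-m)b\int_\R\frac{\tanh t}{\cosh^Nt}\,W^m\ud t .$$
This excludes strict monotonicity, so $W$ is constant. By \eqref{bubble}, $S_m=\Lambda\,\omega^{1-2/m}$. Letting $m\to q$ gives $S_q\geq S_*$. The translates of $\cosh^{-b}t$ give equality.

Now suppose that $m=q$. By \eqref{phi}, both $V^{1/2}\phi_+$ and $V^{1/2}\phi_-$ are fixed by $T$. They are nonzero, because $U$ decays at both ends. Thus $\phi_+=\lambda\phi_-$ for some $\lambda\neq0$, that is,
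$$(e^t+\lambda e^{-t})U'=-b(e^t-\lambda e^{-t})U .$$
If $\lambda<0$, then $U$ would vanish where $e^{2t}=-\lambda$. So $\lambda>0$ and $U=C(e^t+\lambda e^{-t})^{-b}$. Equivalently, $u=C(\lambda+r^2)^{-b}$.

\medskip\noindent
\emph{Step 2: $\kappa>\kappa_*$.} Keep $n,N,s$ fixed, and write $\cG^\kappa$ to display the parameter. Let $G_1,G_2$ be nondecreasing functions of $x$ on $\Sp$. Then $e^{h\Delta_\theta}G_i$ is strictly increasing in $x$, unless $G_i$ is constant. Hence
$$\frac{\mathrm d}{\mathrm dh}\int_{\Sp}G_1e^{h\Delta_\theta}G_2=-\int_{\Sp}\nabla_\theta e^{h\Delta_\theta/2}G_1\cdot\nabla_\theta e^{h\Delta_\theta/2}G_2\leq0,$$
with strict inequality if neither $G_i$ is constant. By \eqref{BT}, \eqref{G2} and Step 1,
$$\langle G,\cG^\kappa G\rangle\leq\langle G^\sharp,\cG^\kappa G^\sharp\rangle\leq\langle G^\sharp,\cG^{\kappa_*}G^\sharp\rangle\leq S_*^{-1}\|G\|_{q'}^2 .$$
Equality forces $G$ to be radial and of one sign. On radial functions $\cG^\kappa=\cG^{\kappa_*}$. So the best constant is $S_*$, and the extremals are the radial extremals of Step 1. This proves (1).

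\medskip\noindent
\emph{Step 3: $\kappa<\kappa_*$.} The radial problem does not involve $\kappa$, so its infimum is $S_*$. Take $m=q$, and let $U$ be the multiple of $\cosh^{-b}t$ that solves \eqref{EL}. Then $\phi_+$ is a positive multiple of $\cosh^{-b-1}t$, and $\phi_+=\cG_{N/2}(V\phi_+)$ by \eqref{inter}.

Now $B_1<N/2$, so $\cG_{B_1}(V\phi_+)>\phi_+$. Therefore $V^{1/2}\cG_{B_1}V^{1/2}$ has norm larger than $1$. The second variation at $U$ is then negative in some direction $\zeta(t)x$. So the best constant is smaller than $S_*$, which proves (2). \qed

\vspace{2em}
\noindent
{\bf Proof of Theorem \ref{thm:Lin}:}

We are in Case II.

(1) Here $1<A<B_0$. For $m<p$, Lemma \ref{lem:min} gives a radial minimizer of \eqref{Sm}. Applying H\"older's inequality to it, we get
$$S_m\geq\mathcal R_{rad}\Big(\int_\Sigma\cosh^{-pb}t\Big)^{\frac2p-\frac2m}.$$
Letting $m\to p$ for a fixed test function yields $\mathcal R\geq\mathcal R_{rad}$. The reverse inequality is trivial. Every extremal is radial by Lemma \ref{lem:min} with $m=p$.

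(2) Here $0\leq A<1$, so $k(\tau)<\sinh\tau$ for all $\tau>0$. By \eqref{G1}, the kernel of $\cG$ is strictly smaller than the kernel for $A=1$, which corresponds to $\gamma=0$. Let $\mathcal R_0$ be the best constant for $\gamma=0$. Then
$$\langle G,\cG G\rangle<\mathcal R_0^{-1}\|G\|_{q'}^2\qquad\text{for all }G\neq0 .$$
On the other hand, test functions concentrating at a point of the unit sphere give $\mathcal R\leq\mathcal R_0$. Hence $\mathcal R=\mathcal R_0$, and it is not attained. \qed

\end{document}
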